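\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cut}{cut}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\FCT}{\textbf{Fundamental-Cut-Test}}
\newcommand{\RB}{\textbf{Rebuild}}
\newcommand{\algo}[1]{\begin{center}\fbox{\begin{minipage}{0.94\linewidth}#1\end{minipage}}\end{center}}

\title{\textbf{Short Fundamental Circuits:\\ Testing Eulerian Subgraphs and Minor-Closed Codes}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one can test whether a subgraph of a known base graph is \emph{Eulerian} with $\poly(1/\eps)$ queries, for \emph{every} base graph and with no bound on the degrees. This answers a question of Goldreich and Ron.

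The tester rests on a theorem about matroids. If every simple minor of a matroid has size at most a constant times its rank, then there is a basis for which all but an $\eps$-fraction of the elements have fundamental circuits of size $\poly(1/\eps)$. We find such a basis by repeatedly discarding a random part of the current basis, contracting the rest, and rebuilding from the heaviest parallel classes.

The same theorem determines which classes of linear codes over a finite field, closed under puncturing and shortening, are testable with a constant number of queries. If the class excludes the cycle matroid of some complete graph, then $\poly(1/\eps)$ queries suffice. Otherwise $\Omega(\log n)$ queries are needed, where $n$ is the length of the code.
\end{abstract}

\section{Introduction}

In \emph{property testing}, an algorithm reads a few positions of its input and must decide whether the input has a property or is $\eps$-far from having it. In a \emph{massively parameterized} problem \cite{New10}, the property is described by a large object, such as a graph or a system of equations, that the algorithm knows in full. Only an assignment of values to the edges or variables is hidden. The basic question is when the number of queries can be bounded in terms of $\eps$ alone.

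For graphs, two such models have received most of the attention. In the \emph{orientation model}, the input assigns a direction to every edge of a known graph. Fischer et al.\ \cite{FLMNY12} showed that testing whether the orientation is Eulerian needs a non-constant number of queries, and a linear number if the error is one-sided. In the \emph{subgraph testing model} of Goldreich and Ron \cite{GR20}, the input says which edges of a known base graph are present. Goldreich and Ron raised the problem of testing whether this subgraph is Eulerian, by which we mean that all its degrees are even.

The Eulerian subgraphs of a graph form a binary linear code, its \emph{cycle code}, so this is also a question about locally testable codes. The code is defined by parity constraints in which every variable occurs twice. Ben-Sasson, Harsha, and Raskhodnikova \cite{BHR05} proved that parity constraints of bounded size, with a bounded number of occurrences per variable, can require linearly many queries. Halevy et al.\ \cite{HLNT07} proved that read-twice CNF formulas are testable with a constant number of queries. Their theorem does not apply to cycle codes, because writing the parity constraints as clauses increases the number of occurrences.

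Cycle codes are closed under puncturing and shortening. Classes with this closure property are called \emph{minor-closed}, since the two operations are deletion and contraction in the matroid of the code. Kashyap \cite{Kas08} and Nelson and van Zwam \cite{NZ15} studied the rate and distance achievable in such classes. We study their testability.

\paragraph{Our contribution.}
We prove three results.
\begin{itemize}
\item For every base graph, being Eulerian is testable with $\poly(1/\eps)$ queries, where the polynomial is absolute (Theorem~\ref{thm:flows}). The same holds for flows over any abelian group with any prescribed demands.
\item A minor-closed class of linear codes over a finite field is testable with a constant number of queries if and only if it excludes the cycle matroid $M(K_t)$ for some $t$. In that case $\poly(1/\eps)$ queries suffice, and otherwise $\Omega(\log n)$ queries are necessary (Theorem~\ref{thm:codes}).
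\item Every matroid whose minors have linear density has a random basis such that each element, with probability at least $1-\eps$, lies in the basis or has a fundamental circuit of size $\poly(1/\eps)$ (Theorem~\ref{thm:basis}).
\end{itemize}
Both upper bounds follow from the third result. Our testers are non-adaptive and have one-sided error. They are also distribution-free: distance may be measured by an unknown distribution from which the tester receives samples.

\paragraph{Short fundamental circuits.}
For graphs, the third result says that \emph{every} connected graph $G=(V,E)$ has a spanning tree in which all but $\eps|E|$ edges have fundamental cuts of size $\poly(1/\eps)$. The closest earlier results concern low-stretch spanning trees, introduced by Alon et al.\ \cite{AKPW95}. The total size of the fundamental cuts equals the total stretch. Hence the trees of Abraham and Neiman \cite{AN12} have total cut size $O(|E|\log |V|\log\log |V|)$; see also the recent work of Hajiaghayi \cite{Haj26} on logarithmic bounds. Such trees give a tester whose complexity is roughly logarithmic in the size of the graph. To our knowledge, no size-independent bound was known for general base graphs, even of bounded degree. A logarithmic factor in the total stretch is unavoidable \cite{AKPW95}, so it is essential that we may ignore a few edges.

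For cycle matroids of graphs with an excluded minor, our theorem is a relative of the low-diameter decomposition of Klein, Plotkin, and Rao \cite{KPR93}. Our proof uses no vertices or distances, and this is what lets it handle cuts in arbitrary graphs and all the codes above. It also does not use the structure theory of matroid minors on which \cite{NZ15} relies.

We use two existing techniques. The first is to contract, group parallel edges, and use the sparsity of the resulting minor to make progress on a constant fraction of the edges. In planar graphs, Czygrinow, Ha\'n\'ckowiak, and Wawrzyniak \cite{CHW08} use this to build clusters, and Czumaj et al.\ \cite{CMOS19} use it to shorten odd cycles when analyzing a bipartiteness tester. The second comes from the proof of Haussler's packing lemma \cite{Hau95}: one compares two vectors that agree on a random set of coordinates by exposing one further coordinate.

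\subsection{Why simpler approaches fail}

The obvious tester checks the parity of the degree at random vertices. It fails already when the base graph is a long cycle and the subgraph is a path with half of the edges. This input is far from Eulerian, but has only two odd vertices. Exploring bounded neighborhoods of the sampled vertices does not help. One has to compare distant edges, that is, check a cut that does not lie in any small ball.

One could next try to break the base graph into small pieces by removing few edges. This is impossible for expanders. A general base graph may combine both difficulties at many scales, as when the edges of an expander are replaced by paths and grids of different sizes.

Finally, one could build the basis by contracting more and more elements. In a planar graph one contracts stars, which keeps the diameters of clusters under control. A general matroid has no clusters, and once the contracted set spans an element through a long circuit, further contractions never shorten that circuit. Our construction therefore undoes a random part of its earlier choices in every round.

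\section{Preliminaries}

\paragraph{Property testing.}
Let $E$ be a finite nonempty set, let $\mathcal P\subseteq\Sigma^E$ be nonempty, and let $\mu$ be a probability distribution on $E$. An input $x\in\Sigma^E$ is \emph{$\eps$-far} from $\mathcal P$ if $\mu(\{e:x_e\ne y_e\})>\eps$ for every $y\in\mathcal P$. An \emph{$\eps$-tester} knows $\mathcal P$ and may query entries of $x$. It must accept members of $\mathcal P$, and reject $\eps$-far inputs, each with probability at least $2/3$. It has \emph{one-sided error} if it always accepts members of $\mathcal P$. It is \emph{non-adaptive} if its queries do not depend on earlier answers.

By default $\mu$ is uniform. A \emph{distribution-free} tester must work for every $\mu$, given only independent samples from it. We count each sample as a query. Throughout, $0<\eps<1$.

\paragraph{Flows.}
Let $G=(V,E)$ be a graph, possibly with loops and parallel edges, and fix a direction for each edge. Let $A$ be an abelian group and let $b:V\to A$. A vector $x\in A^E$ is a \emph{$b$-flow} if, at every vertex $v$, the sum over incoming edges minus the sum over outgoing edges equals $b(v)$. We always assume that a $b$-flow exists. For $A=\mathbb Z_2$ and $b=0$, the $b$-flows are the Eulerian subgraphs.

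By a \emph{spanning forest} we mean a maximal acyclic edge set. If $T$ is a spanning forest and $e\in T$, let $S_e$ be the vertex set of the component of $(V,T-e)$ that contains the head of $e$. The \emph{fundamental cut} $\cut_T(e)$ consists of the edges of $G$ with exactly one end in $S_e$. Its only edge in $T$ is $e$.

\paragraph{Basic properties of matroids.}
We follow Oxley \cite{Oxl11}. All matroids are finite; $r$ denotes rank and $\cl$ denotes closure. We write $S+e$ and $S-e$ for $S\cup\{e\}$ and $S\setminus\{e\}$. A \emph{point} is a parallel class of non-loop elements. A \emph{line} of a simple matroid is a flat of rank two. Two distinct lines share at most one element.

For a basis $B$ and an element $e$, there is a unique minimal subset $\supp_B(e)$ of $B$ that spans $e$. Thus, for every $S\subseteq B$,
\begin{equation}\label{eq:supp}
 e\in\cl(S)\quad\Longleftrightarrow\quad \supp_B(e)\subseteq S.
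\end{equation}
We call $\ell_B(e)=|\supp_B(e)|$ the \emph{length} of $e$. If $e\in B$, then $\supp_B(e)=\{e\}$. Otherwise $\supp_B(e)+e$ is the fundamental circuit of $e$.

\begin{definition}
Let $c$ be a positive integer. A matroid is \emph{$c$-sparse} if each of its minors $N$ has at most $c\cdot r(N)$ points.
\end{definition}

The bases of the \emph{cographic matroid} $M^*(G)$ are the complements of the spanning forests of $G$. If $B=E\setminus T$ and $e\in T$, then the fundamental circuit of $e$ is $\cut_T(e)$. The following fact is well known.

\begin{fact}\label{fact:cographic}
For every graph $G$, the matroid $M^*(G)$ is $3$-sparse.
\end{fact}

\begin{proof}
Minors of cographic matroids are cographic, so it suffices to bound the size of a nonempty simple cographic matroid. Write it as $M^*(H)$ with $H$ connected, and let $H$ have $n$ vertices and $m$ edges. Its rank is $m-n+1$. If $n=1$, this equals $m$. Otherwise simplicity implies that every cut of $H$ has at least three edges. Then $3n\le 2m$, and the rank exceeds $m/3$.
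\end{proof}

\paragraph{Notation.}
For $0<\delta<1$ we put
\begin{equation}\label{eq:param}
 K=20c^3,\qquad k=\lceil 2c\ln(2/\delta)\rceil,\qquad
 L(c,\delta)=K^k\le K\,(2/\delta)^{2c\ln K}.
\end{equation}
When the elements have positive weights $w$, we write $w(X)$ for the total weight of a set $X$, and $W(N)$ for the total weight of the non-loops of a matroid $N$.

\section{Algorithm \FCT}

The algorithm takes as parameters an integer $L$ and a distribution $\mathcal T$ on spanning forests of $G$. Neither depends on the input $x$.

\algo{
\FCT$(G,b,x,\eps)$:
\begin{itemize}
\item Repeat $\lceil 4/\eps\rceil$ times, independently:
 \begin{itemize}
 \item[$\circ$] Draw a spanning forest $T$ from $\mathcal T$ and, independently, an edge $e$ from $\mu$.
 \item[$\circ$] If $e\in T$ and $|\cut_T(e)|\le L$, query $x$ on $\cut_T(e)$, and \textbf{reject} if the net flow into $S_e$ differs from $\sum_{v\in S_e}b(v)$.
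 \end{itemize}
\item If no repetition has rejected, \textbf{accept}.
\end{itemize}}

\begin{theorem}\label{thm:flows}
For every graph $G$ and every $\eps$, one can choose $L=O(\eps^{-38})$ and $\mathcal T$ so that, for all $A$, $b$, and $\mu$,
\begin{itemize}
\item if $x$ is a $b$-flow, then \FCT{} accepts, and
\item if $x$ is $\eps$-far from the set of $b$-flows, then \FCT{} rejects with probability at least $2/3$.
\end{itemize}
In particular, for every base graph, being Eulerian has a non-adaptive, distribution-free $\eps$-tester with one-sided error and $O(\eps^{-39})$ queries. The implied constants are absolute.
\end{theorem}

The distribution $\mathcal T$ comes from our main structural result.

\begin{theorem}\label{thm:basis}
Let $M$ be a $c$-sparse matroid on a set $E$ and let $0<\delta<1$. There is a distribution on the bases $B$ of $M$ such that
\[
 \Pr\bigl[\ell_B(e)\ge L(c,\delta)\bigr]\le\delta\qquad\text{for every } e\in E.
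\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:flows}, assuming Theorem~\ref{thm:basis}]
Apply Theorem~\ref{thm:basis} to $M^*(G)$ with $c=3$ and $\delta=\eps/2$. Let $T$ be the complement of the random basis, and let $L=L(3,\eps/2)$. Since $6\ln 540<38$, we have $L=O(\eps^{-38})$. For $e\in T$ we have $|\cut_T(e)|=\ell_{E\setminus T}(e)+1$. So for each fixed $e$, the probability that $e\in T$ and $|\cut_T(e)|>L$ is at most $\eps/2$.

The equation checked at $e$ is the sum of the vertex equations over $S_e$. Hence every $b$-flow is accepted.

Now let $x$ be $\eps$-far, and fix $T$. Starting from any $b$-flow and adding a suitable circulation around each fundamental cycle, we obtain a $b$-flow $y$ that agrees with $x$ outside $T$. For $e\in T$, the vectors $x$ and $y$ agree on $\cut_T(e)-e$. Therefore $x$ violates the equation at $e$ exactly when $x_e\ne y_e$, and these edges have $\mu$-measure more than $\eps$. This holds for every $T$. After discarding the event that the cut is too large, each repetition rejects with probability at least $\eps/2$. The acceptance probability is at most $(1-\eps/2)^{4/\eps}\le\exp(-2)<1/3$.
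\end{proof}

\subsection{Outline of the proof of Theorem~\ref{thm:basis}}

By the minimax theorem, it is enough to fix positive weights $w$ on $E$ and find one basis for which the long elements have small total weight. We measure the quality of a basis $B$ at scale $1/p$, where $0<p\le1$, by
\[
 \Phi_p(B)=\sum_{e\in E}w(e)\,h_p(\ell_B(e)),\qquad h_p(s)=1-(1-p)^s,
\]
with $h_p(0)=0$. Note that $h_p(s)\le\min\{1,ps\}$, and that $h_p(s)\ge1/2$ when $s\ge1/p$.

In one round we discard each element of $B$ with probability $p$ and contract the others. The expected weight of the elements that are no longer spanned is exactly $\Phi_p(B)$. The contracted matroid is sparse, so it has a basis whose parallel classes carry a $1/c$-fraction of this weight. We complete the new basis with a random representative of each of these classes.

The difficulty is that two elements may be parallel in the contraction only because of a very long circuit of $M$. The main lemma shows that, on average, this circuit has size $O(c^2/p)$. At the larger scale $K/p$ such circuits contribute little. So each round multiplies the scale by $K$ and reduces the potential by a constant factor.

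\section{Constructing a basis with short fundamental circuits}
\label{sec:construct}

Throughout this section $M$ is a $c$-sparse matroid on $E$, with positive weights $w$. We give the whole proof of Theorem~\ref{thm:basis} apart from Lemma~\ref{lem:main}, which is proved in Section~\ref{sec:main}.

\subsection{Finding heavy points}

\begin{lemma}\label{lem:heavy}
Every minor $N$ of $M$ has a collection $\mathcal J$ of points, of total weight at least $W(N)/c$, such that choosing one element from each point of $\mathcal J$ always gives a basis of $N$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_m$ be the points of $N$, with weights $w_1\ge\dots\ge w_m$, and put $w_{m+1}=0$. Place $X_j$ in $\mathcal J$ if it is not spanned by the earlier points. Any choice of representatives is then a basis. The number $a_j$ of points selected among the first $j$ equals the rank of $X_1\cup\dots\cup X_j$, so $a_j\ge j/c$ by sparsity. The selected weight is
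\[
 \sum_{j=1}^m a_j(w_j-w_{j+1})\ge\frac1c\sum_{j=1}^m j\,(w_j-w_{j+1})=\frac{W(N)}c. \qedhere
\]
\end{proof}

\subsection{Passing from one scale to the next}

Fix a basis $B$ and $0<p\le 1$. For $R\subseteq B$, let
\[
 N_R=M/(B\setminus R).
\]

\algo{
\RB$(B,p)$:
\begin{itemize}
\item Form $R\subseteq B$ by including each element independently with probability $p$.
\item Let $\mathcal J$ be the collection of points of $N_R$ given by Lemma~\ref{lem:heavy}.
\item From each $X\in\mathcal J$ choose a representative, taking $e'\in X$ with probability $w(e')/w(X)$.
\item Return the union $B'$ of $B\setminus R$ and the representatives.
\end{itemize}}

The set $B\setminus R$ is independent and the representatives form a basis of $N_R$. So $B'$ is a basis of $M$.

Call an element $e\in E$ \emph{hit} if $\supp_B(e)$ meets $R$. By \eqref{eq:supp}, the hit elements are exactly the non-loops of $N_R$. An element $e$ is hit with probability $h_p(\ell_B(e))$, and hence
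\begin{equation}\label{eq:hit}
 \Ex\,W(N_R)=\Phi_p(B).
\end{equation}

Suppose that $e$ and $e'$ lie in the same point of $N_R$. For every $f\in B\setminus R$, both are non-loops of $N_{R+f}$. Define
\[
 D_R(e,e')=\{f\in B\setminus R:\ e\text{ and }e'\text{ lie in different points of }N_{R+f}\}.
\]

\begin{lemma}\label{lem:length}
If $e$ is not hit, then $\ell_{B'}(e)=\ell_B(e)$. If $e$ lies in a point of $\mathcal J$ whose representative is $e'$, then $\ell_{B'}(e)\le 1+|D_R(e,e')|$.
\end{lemma}

\begin{proof}
In the first case $\supp_B(e)\subseteq B\setminus R\subseteq B'$, so the support is unchanged.

In the second case $e$ is spanned in $M$ by the set $S=(B\setminus R)+e'$, which is contained in $B'$. By \eqref{eq:supp}, $\supp_{B'}(e)\subseteq S$. Let $f\in B\setminus R$ be outside $D_R(e,e')$. Then $e$ and $e'$ lie in the same point of $N_{R+f}$, which means that $e\in\cl_M(S-f)$. Applying \eqref{eq:supp} again gives $f\notin\supp_{B'}(e)$. Thus $\supp_{B'}(e)\subseteq D_R(e,e')+e'$.
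\end{proof}

To control the new lengths we therefore need to bound
\[
 \Delta(R)=\sum_{X\text{ point of }N_R}\ \sum_{e,e'\in X}\frac{w(e)w(e')}{w(X)}\,|D_R(e,e')|.
\]
Here and below, sums over $e,e'$ range over ordered pairs.

\begin{lemma}[Main lemma]\label{lem:main}
If $R$ contains each element of $B$ independently with probability $p$, then
\[
 \Ex\,\Delta(R)\le\frac{8c^2}{p}\,\Phi_p(B).
\]
\end{lemma}

\begin{lemma}[One round]\label{lem:round}
The basis $B'$ returned by \RB$(B,p)$ satisfies
\[
 \Ex\,\Phi_{p/K}(B')\le\Bigl(1-\frac1{2c}\Bigr)\Phi_p(B).
\]
\end{lemma}

\begin{proof}
We split the sum defining $\Phi_{p/K}(B')$ into three parts.

\emph{Elements that are not hit.} These keep their lengths, and those of length zero contribute nothing. An element $e$ with $\ell_B(e)=s\ge1$ contributes to this part, in expectation,
\[
 w(e)(1-p)^s\,h_{p/K}(s)\le\frac{w(e)}K\,ps(1-p)^s\le\frac{w(e)}K\,h_p(s).
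\]
The last inequality holds because $ps(1-p)^s$ is at most the probability of exactly one success in $s$ trials with success probability $p$. So the expectation of this part is at most $\Phi_p(B)/K$.

\emph{Hit elements outside the points of $\mathcal J$.} Their weight is at most $(1-1/c)W(N_R)$. Since $h_{p/K}\le1$, equation \eqref{eq:hit} bounds the expectation of this part by $(1-1/c)\Phi_p(B)$.

\emph{Elements in the points of $\mathcal J$.} Condition on $R$ and $\mathcal J$. By Lemma~\ref{lem:length}, the expectation of this part over the choice of representatives is at most
\[
 \frac pK\sum_{X\in\mathcal J}\ \sum_{e,e'\in X}\frac{w(e)w(e')}{w(X)}\bigl(1+|D_R(e,e')|\bigr)
 \le\frac pK\bigl(W(N_R)+\Delta(R)\bigr).
\]
By \eqref{eq:hit}, Lemma~\ref{lem:main}, and $p\le1$, averaging over $R$ gives at most $(1+8c^2)\Phi_p(B)/K$.

The three bounds add up to $\bigl(1-1/c+(2+8c^2)/K\bigr)\Phi_p(B)$. Finally, $(2+8c^2)/K\le 10c^2/(20c^3)=1/(2c)$.
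\end{proof}

\subsection{Proof of Theorem~\ref{thm:basis}}

Let $B_0$ be any basis. For $i=0,\dots,k-1$, let $B_{i+1}$ be the output of \RB$(B_i,K^{-i})$. We have $\Phi_1(B_0)\le w(E)$, so Lemma~\ref{lem:round} and \eqref{eq:param} give
\[
 \Ex\,\Phi_{K^{-k}}(B_k)\le\Bigl(1-\frac1{2c}\Bigr)^k w(E)\le\frac\delta2\,w(E).
\]
An element $e$ of length at least $K^k=L(c,\delta)$ contributes at least $w(e)/2$ to this potential. Hence
\begin{equation}\label{eq:weighted}
 \Ex\; w\bigl(\{e:\ell_{B_k}(e)\ge L(c,\delta)\}\bigr)\le\delta\,w(E).
\end{equation}

It remains to remove the dependence on $w$, which we do with a zero-sum game as in \cite{AKPW95}. One player chooses a basis $B$ and the other an element $e$. The first player pays $1$ if $\ell_B(e)\ge L(c,\delta)$, and $0$ otherwise. By \eqref{eq:weighted}, against every strictly positive distribution on $E$ some basis pays at most $\delta$ in expectation. There are finitely many bases, so by continuity this holds against every distribution on $E$. The minimax theorem gives a distribution on bases that pays at most $\delta$ against every element. \qed

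\medskip
When $\mu$ is uniform, the minimax step can be skipped. The proof of Theorem~\ref{thm:flows} only needs the bound on long cuts for a random edge, and this is \eqref{eq:weighted} with unit weights. The forest is then produced by $O(\log(2/\eps))$ calls to \RB, each taking polynomial time and making no queries to $x$.

\section{Proof of Lemma~\ref{lem:main}}
\label{sec:main}

If $f\in D_R(e,e')$, then $e$ and $e'$ are not parallel in $N_{R+f}$ but become parallel when $f$ is contracted. So $e$, $e'$, and $f$ are collinear in $N_{R+f}$. We first show that sparse matroids have few collinearities, then derive a weighted form of this bound, and finally average over $R$. The bound on collinearities takes the place of the density bound for one-inclusion graphs in Haussler's argument \cite{Hau95}.

The first step bounds the rank by random sampling, in the manner of the Katz--Trevisan bound for locally decodable codes \cite{KT00}.

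\begin{lemma}\label{lem:lines}
If $N$ is a simple $c$-sparse matroid on a set $Y$, then
\[
 \sum_{\lambda\text{ line of }N}(|\lambda|-2)\le c^2|Y|.
\]
\end{lemma}

\begin{proof}
Call a line \emph{long} if it has at least three elements. Deleting an element decreases the sum by the number of long lines through it, and leaves a simple $c$-sparse matroid. By induction on $|Y|$, it suffices to show that if $Y\neq\emptyset$, then some element lies on at most $c^2$ long lines.

Let $d$ be the minimum number of long lines through an element. We may assume $d\ge1$. Give the elements independent uniform labels in $[0,1]$, and let $Z$ consist of the elements that are not spanned by those with smaller labels. Almost surely the labels are distinct, and then $Z$ is a basis.

Fix $y\in Y$. On each of $d$ long lines through $y$, choose a pair of elements other than $y$. These pairs are disjoint, and each spans $y$. If $y\in Z$, then no pair has both labels below that of $y$. Therefore
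\[
 \Pr[y\in Z]\le\int_0^1(1-s^2)^d\,ds\le\int_0^\infty \exp(-d\cdot s^2)\,ds=\sqrt{\frac{\pi}{4d}}\le\frac1{\sqrt d}.
\]
It follows that $|Y|/c\le r(N)=\Ex|Z|\le|Y|/\sqrt d$, and so $d\le c^2$.
\end{proof}

Let $N$ be a matroid with positive weights $w$, and let $f$ be a non-loop. Every point of $N/f$ is a union of points of $N$. We measure how much merging is caused by contracting $f$ by
\[
 \sigma_N(f)=\sum_{X\text{ point of }N/f}\ \
 \sum_{\substack{e,e'\in X\\ \text{in different points of }N}}\frac{w(e)w(e')}{w(X)}.
\]

\begin{lemma}\label{lem:merge}
If $N$ is $c$-sparse and $I$ is independent in $N$, then $\sum_{f\in I}\sigma_N(f)\le 8c^2\,W(N)$.
\end{lemma}

\begin{proof}
Delete the loops, and replace each point by one of its elements carrying the weight of the whole point. A point contains at most one element of $I$, and we keep that element if there is one. Neither side of the inequality changes, so we may assume that $N$ is simple. The points of $N/f$ are then the sets $\lambda-f$, where $\lambda$ is a line through $f$.

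Write $z^+=\max\{z,0\}$. We claim that every set $U$ of elements satisfies
\begin{equation}\label{eq:unweighted}
 \sum_{f\in I}\ \sum_{\lambda\ni f}\bigl(|(\lambda-f)\cap U|-1\bigr)^+\le4c^2|U|.
\end{equation}
Let $Y=U\cup(I\cap\cl(U))$. Since $I$ is independent, $|I\cap\cl(U)|\le r(U)\le|U|$, and so $|Y|\le2|U|$. Consider a pair $(f,\lambda)$ whose term is nonzero. Then $\lambda$ contains two elements of $U$, so $f\in\cl(U)$ and $f\in Y$. Consequently $\lambda\cap Y$ is a line of the restriction $N|Y$, and the term is at most $|\lambda\cap Y|-2$. The line $\lambda\cap Y$ determines $\lambda$, and $\lambda$ contains at most two elements of $I$. Thus each line of $N|Y$ arises from at most two pairs. By Lemma~\ref{lem:lines} applied to $N|Y$, the left side of \eqref{eq:unweighted} is at most $2c^2|Y|\le4c^2|U|$, as claimed.

We now introduce the weights. For $s\ge0$, let $U_s=\{e:w(e)>s\}$. If $X$ is a nonempty set whose largest weight is $a$, then
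\[
 \sum_{\substack{e,e'\in X\\ e\ne e'}}\frac{w(e)w(e')}{w(X)}
 \le\frac{w(X)^2-a^2}{w(X)}
 \le2\bigl(w(X)-a\bigr)
 =2\int_0^\infty\bigl(|X\cap U_s|-1\bigr)^+ds.
\]
Sum this inequality over the sets $X=\lambda-f$ with $f\in I$ and $\lambda\ni f$, and apply \eqref{eq:unweighted} to each $U_s$. We obtain
\[
 \sum_{f\in I}\sigma_N(f)\le 8c^2\int_0^\infty|U_s|\,ds=8c^2\,W(N). \qedhere
\]
\end{proof}

\subsection{Completing the proof of Lemma~\ref{lem:main}}

For $f\in B\setminus R$ we have $N_{R+f}/f=N_R$. Counting the members $f$ of the sets $D_R(e,e')$ one at a time therefore gives
\[
 \Delta(R)=\sum_{f\in B\setminus R}\sigma_{N_{R+f}}(f).
\]
Let $\pi(R)$ be the probability that the random subset of $B$ equals $R$. For $f\in B\setminus R$ we have $\pi(R)=\frac{1-p}{p}\,\pi(R+f)$. Substituting $I=R+f$, we get
\[
 \Ex\,\Delta(R)=\frac{1-p}{p}\sum_{I\subseteq B}\pi(I)\sum_{f\in I}\sigma_{N_I}(f).
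\]
Each $N_I$ is $c$-sparse and has $I$ as a basis. By Lemma~\ref{lem:merge} and \eqref{eq:hit},
\[
 \Ex\,\Delta(R)\le\frac{8c^2}{p}\sum_{I\subseteq B}\pi(I)\,W(N_I)=\frac{8c^2}{p}\,\Phi_p(B).
\]
This proves Lemma~\ref{lem:main}, and with it Theorems~\ref{thm:basis} and~\ref{thm:flows}. \qed

\section{Extending the tester to minor-closed classes of codes}

Let $\F$ be a finite field. The matroid $M(C)$ of a linear code $C\subseteq\F^E$ is the column matroid of a generator matrix. Equivalently, the rank of $S\subseteq E$ is the dimension of the projection of $C$ onto $S$. \emph{Puncturing} at $e$ removes that coordinate from all codewords. \emph{Shortening} at $e$ keeps only the codewords that vanish at $e$, and then removes the coordinate. These operations delete and contract $e$ in $M(C)$, respectively.

A class $\mathcal C$ of $\F$-linear codes is \emph{minor-closed} if it is closed under both operations. We say that it \emph{excludes} a matroid $N$ if no $C\in\mathcal C$ has $M(C)\cong N$. For a minor-closed class, this means that no $M(C)$ has a minor isomorphic to $N$. For a graph $H$, we write $M(H)$ for its cycle matroid, whose circuits are the cycles of $H$.

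We use two published results.

\begin{fact}[Geelen and Whittle \cite{GW03}]\label{fact:GW}
For every finite field $\F$ and every positive integer $t$ there is an integer $c$ such that every simple $\F$-representable matroid $N$ with no $M(K_t)$-minor has at most $c\cdot r(N)$ elements.
\end{fact}

\begin{fact}[Erd\H{o}s and Sachs \cite{ES63}]\label{fact:ES}
For every $g\ge3$ there is a $16$-regular graph of girth at least $g$ with at most $2^{O(g)}$ vertices.
\end{fact}

\begin{theorem}\label{thm:codes}
Let $\mathcal C$ be a minor-closed class of linear codes over a finite field $\F$.
\begin{itemize}
\item[(a)] Suppose that $\mathcal C$ excludes $M(K_t)$ for some $t$. Then every code in $\mathcal C$ has a non-adaptive, distribution-free $\eps$-tester with one-sided error and at most $(2/\eps)^a$ queries, where $a$ depends only on $\F$ and $t$.
\item[(b)] Otherwise, $\mathcal C$ contains codes of arbitrarily large length $n$ for which every $\frac18$-tester makes $\Omega(\log n)$ queries. This holds for the uniform distribution, even for adaptive testers with two-sided error.
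\end{itemize}
\end{theorem}

\begin{proof}
(a) By Fact~\ref{fact:GW}, there is $c=c(\F,t)$ such that $M(C)$ is $c$-sparse for all $C\in\mathcal C$. Fix $C\subseteq\F^E$ in the class, and put $L=L(c,\eps/2)$.

For a basis $B$ of $M(C)$, every assignment to $B$ extends to a unique codeword. For $e\notin B$, expressing column $e$ of the generator matrix in terms of the columns in $B$ gives an equation
\begin{equation}\label{eq:check}
 y_e=\sum_{f\in\supp_B(e)}\alpha_{e,f}\,y_f
\end{equation}
that holds for all $y\in C$. The tester repeats the following step $\lceil4/\eps\rceil$ times. It draws $B$ from the distribution of Theorem~\ref{thm:basis} with $\delta=\eps/2$, and independently draws $e$ from $\mu$. If $e\notin B$ and $\ell_B(e)<L$, it checks whether $x$ satisfies \eqref{eq:check}, and rejects if not. Each step uses one sample and at most $L$ entries of $x$, so \eqref{eq:param} gives the stated query bound.

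Codewords are never rejected. Suppose that $x$ is $\eps$-far from $C$. For any $B$, the equations that $x$ violates are indexed by the coordinates at which $x$ differs from the codeword that agrees with it on $B$. These have $\mu$-measure more than $\eps$. Since $\Pr[\ell_B(e)\ge L]\le\eps/2$, each step rejects with probability at least $\eps/2$. The tester therefore rejects with probability at least $1-\exp(-2)>2/3$.

(b) We use the standard argument from dual distance (cf.\ \cite{BHR05}). Let $H$ be a graph given by Fact~\ref{fact:ES}, and let $n=8|V(H)|$ be its number of edges. Then $g=\Omega(\log n)$, and $n\to\infty$ as $g\to\infty$. The matroid $M(H)$ is a restriction of $M(K_{|V(H)|})$. By puncturing, we find $C\in\mathcal C$ with $M(C)\cong M(H)$. This code has length $n$ and dimension at most $n/8$.

Every set of fewer than $g$ coordinates is independent in $M(C)$, so a uniformly random codeword is uniformly distributed on that set. A decision tree of depth less than $g$ thus reaches each leaf with the same probability on a uniform codeword as on a uniform word of $\F^n$. Hence a tester with fewer than $g$ queries accepts these two random inputs with equal probability.

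Let $q=|\F|$. The number of words within Hamming distance $n/8$ of $C$ is at most
\[
 |C|\binom{n}{n/8}q^{n/8}\le q^{n/8}\cdot2^{0.55n}\cdot q^{n/8}\le q^{0.8n},
\]
since the binary entropy of $1/8$ is less than $0.55$. So a uniform word is $\frac18$-far from $C$ with probability at least $1-2^{-n/5}$. A tester must accept a uniform codeword with probability at least $2/3$, and a uniform word with probability at most $1/3+2^{-n/5}$. For large $n$ these differ, so the tester needs at least $g$ queries.
\end{proof}

\section{Conclusions}

We have shown that Eulerian subgraphs of any base graph are testable with $\poly(1/\eps)$ queries. Over a finite field, the cycle matroids of complete graphs are the only obstruction to such a bound in a minor-closed class of linear codes.

Our exponents are large, and we have not optimized them. In Theorem~\ref{thm:basis} the exponent of $1/\delta$ is $O(c\log(2c))$. It would be interesting to know whether $L(c,\delta)$ can be replaced by $O_c(1/\delta)$, and whether Eulerian subgraphs can be tested with $\widetilde O(1/\eps)$ queries.

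Theorem~\ref{thm:codes} also leaves open the exact complexity in case (b). The class of all binary linear codes needs linearly many queries \cite{BHR05}. Does every other minor-closed class of binary linear codes have testers with $\poly(\log n,1/\eps)$ queries?

\end{document}
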